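\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\supp}{supp}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\K{\mathcal K_\delta}
\def\N{\mathcal N_\delta}
\def\E{\mathcal E}
\def\J{\mathcal J}
\def\1{\mathbf 1}
\def\lo{G^{\mathrm{lo}}}
\def\hi{G^{\mathrm{hi}}}

\begin{document}
\title{Hairbrushes and sharp maximal estimates for Kakeya sets of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Wolff's hairbrush argument \cite{Wo} shows that Kakeya sets of lines in $\R^n$ have dimension at least $\frac{n+2}2$. Our purpose is to make this argument work for curves, and to use it to find the sharp range of maximal estimates for parabolas in $\R^3$.

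The curves come from H\"ormander's oscillatory integrals \cite{H}. Put $d=n-1$, and let $\varphi(x,t,y)$, with $x,y\in\R^d$, be a smooth phase with $\partial_x\partial_y\varphi$ invertible. The curve with direction $y$ and centre $\omega$ is $\{(x,t):\nabla_y\varphi=\omega\}$. We assume H\"ormander's criterion, that the derivative of $\nabla_y^2\varphi$ along each curve is invertible. A curved Kakeya set contains a curve in each direction, and $\K f(y)$ is the supremum of the averages of $|f|$ over $\delta$-tubes about curves with direction $y$. The following is a form of Question 3 of Wisewell \cite{W}.

\begin{que}\label{que}
For a given family of curves, which $p$ and $q$ admit the optimal bound
\begin{equation}\label{best}
\|\K\|_{p\to q}\lesssim_\eps\delta^{1-n/p-\eps}\quad\text{for all }\eps>0\,?
\end{equation}
\end{que}

Wisewell concentrated on the parabolas
\begin{equation}\label{parab}
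x=\omega-ty-t^2Cy,\qquad \det(I+2tC)\ne0\ \text{ for }|t|\le1.
\end{equation}
She also studied their Nikodym maximal function $\N$, in which $y$ and $\omega$ exchange roles and $t$ stays away from $0$. She proved \eqref{best} for $p\le\frac{n+1}2$ and $q\le(n-1)p'$. For $n=3$ and non-scalar $C$ she disproved it for $p>5/2$, for $p>7/3$ if $\tr C=0$, and for $p>2$ if $C^2=0$. Her hairbrush argument gave the following.

\begin{thm}[{\cite[Theorem 12]{W}}]\label{old}
If $C^2=0$, then $\|\N\|_{n\to n}\lesssim_\eps\delta^{-\frac{n-2}{2n}-\eps}$.
\end{thm}

The hypothesis allows a hairbrush to be sorted into surfaces. Guo, Guth, Nadjimzadah, Shen and Zhang \cite{GGNSZ} ask for which curves Wolff's argument can be run, and show that the surfaces exist only when the curves can be straightened.

For other curves the known results are weaker. Bourgain and Guth \cite{BG} obtained dimension $\frac{n+2}2$ for all phases when $n$ is even. For odd $n$, small gains over $\frac{n+1}2$ were found under non-compression hypotheses in \cite{DGGZ,CGG,GLX}. The best for generic phases is due to Guo, Liu and Xi \cite{GLX}, and in $\R^3$ it is $2+\frac17$. Sogge \cite{S} reached $7/3$ for geodesics of certain manifolds. Nadjimzadah \cite{N1}, whose method is the closest to ours, reached $2.348\ldots$ for an open class of translation-invariant phases by estimating curved hairbrushes.

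Recently Nadjimzadah \cite{N2} lifted curves to lines in higher dimensions. Given the Kakeya conjecture, which follows from a result announced in \cite{O2}, this determines the least dimension of Kakeya \emph{sets} of parabolas, and gives full dimension for a dense class of families. That class is not known to contain an open set. The lifted maximal estimates for \eqref{parab} in $\R^3$ have $p=4$ or $5$, and interpolation with them gives no case of \eqref{best} with $p>2$. Our theorems use none of these announced results.

We answer Question~\ref{que} for parabolas in $\R^3$ (Corollary~\ref{cor}). Let $C$ be non-scalar with $C^2\ne0$, and put
$$\Delta(t)=\tr C+4t\det C.$$
For both $\K$ and $\N$, the largest $p$ allowed in \eqref{best} is exactly
$$5/2\ \text{ if $\Delta$ has no zero on the $t$-interval},\qquad 7/3\ \text{ otherwise}.$$
We also find the exact range of $q$, and remove the hypothesis from Theorem~\ref{old} when $n=3$. These facts are cases of Theorem~\ref{main}, which covers every family $x=\omega-A(t)y$ in $\R^3$. The examples are in Section~\ref{sec:neg} and the estimates in Section~\ref{sec:geom}. In Section~\ref{sec:most} we prove the dimension bound $\frac{n+2}2$ for an open dense set of phases in every dimension (Theorem~\ref{generic}). This is new for odd $n$, and in $\R^3$ it raises $2+\frac17$ to $\frac52$.

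Both theorems rest on a Hairbrush Lemma, proved in Section~\ref{sec:brush}, which needs no surfaces. Averaging along the bristles of a hairbrush obeys H\"ormander's non-degenerate $L^2$ estimate, except at certain frequencies that depend on the stem. We play several stems against each other to avoid these frequencies. Besides Wolff's counting, we borrow the high--low splitting of \cite{GSW} and the broad--narrow induction of \cite{BG}. The anisotropic rescaling is of the kind used for the hyperbolic paraboloid \cite{V}.

\subsection{Notation}
Write $z=(\omega,y)$ and parametrise the curves as $(\pi_tz,t)$, with $t$ in a compact interval $T$. Then
$$d\pi_t=M_z(t)\big(d\omega-A_z(t)\,dy\big),\qquad A_z(t)=\nabla_y^2\varphi(\pi_tz,t,y),$$
with $M_z$ and $\dot A_z$ invertible. A family is \emph{linear} if $\pi_tz=\omega-A(t)y$, where $A$ is smooth, not necessarily symmetric, and $\det\dot A\ne0$. In that case $y$ ranges over the unit ball and $\omega$ over $\R^d$. By translation invariance, confining $\omega$ to a ball changes $\|\K\|_{p\to q}$ only by a constant when $q\ge p$.

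The parabolas are linear with $A=B(t):=tI+t^2C$. The change of variable $x\mapsto-B(t)^{-1}x$ turns $\N$ into the operator $\K$ for $A=B^{-1}$.

Let $B_r$ be the ball of radius $r$ about $0$. A measure $\nu$ has total mass $\|\nu\|$, and $\nu^*(\E):=\sup_z\nu(z+\E)$. Put
$$Xf(z)=\int_Tf(\pi_tz,t)\,dt,\qquad X_\delta f=X\big(f*\1_{B_\delta}/|B_\delta|\big).$$
Convolutions and Fourier transforms of functions are in $x$ only. If $\hat h$ is supported in $|\xi|\lesssim1/\delta$, then $h^\sharp:=|h|*\delta^{-d}(1+|\cdot|/\delta)^{-d-1}$ satisfies
\begin{equation}\label{sharp}
X|h|\lesssim X_\delta h^\sharp,\qquad\|h^\sharp\|_2\lesssim\|h\|_2,\qquad\|h^\sharp\|_\infty\lesssim\|h\|_\infty .
\end{equation}

\section{Negative results for quadratic curves}\label{sec:neg}
Here $n=3$ and the family is linear. The examples extend those of Bourgain \cite{B} and Wisewell. Let $J\subset T$ be an interval. Let $\E\supset B_\delta$ be a symmetric convex body in $\R^4$ whose projection $P\E$ to the $y$-plane lies in the unit disc. If $f$ is the characteristic function of $\{(x,t):t\in J,\ x\in2\pi_t\E\}$, then $\K f\gtrsim|J|$ on $P\E$. Hence
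\begin{equation}\label{test}
\|\K\|_{p\to q}^p\gtrsim\frac{|J|^{p-1}|P\E|^{p/q}}{S(J,\E)},\qquad\text{where }S(J,\E):=\sup_{t\in J}|\pi_t\E|.
\end{equation}

\begin{defn}
We say that $A$ has \emph{order at most $m$} if $\sup_{t\in J}|\det(W-A(t))|\gtrsim|J|^m$ uniformly over real matrices $W$ and intervals $J\subset T$. It has \emph{order $m$} if, in addition, one of these determinants has a zero of order $m$ in $T$.
\end{defn}

\begin{prop}\label{neg}
Suppose that some $\det(W-A(t))$ vanishes to order $m\ge3$ at $t_0\in T$. Then $\|\K\|_{p\to q}\gtrsim\delta^{-\frac{m+1-p}{mp}}$, and \eqref{best} can hold only if
\begin{equation}\label{region}
p\le2+\frac1{m-1},\qquad\frac1q\ge\max\Big\{\frac1{2p'},\ (m-1)\Big(1-\frac2p\Big)\Big\}.
\end{equation}
Such a zero, with $m=3$, exists at any $t_0$ where $\ddot A\dot A^{-1}$ is not scalar.
\end{prop}
\begin{proof}
Let $J\ni t_0$ have length $r=\delta^{1/m}$, and take $\E=\{(Wy,y):y\in Y\}+B_\delta$. If $Y$ is a small fixed disc, then $S\lesssim\delta$. This gives the lower bound and the restriction on $p$.

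Next let $Y$ be an ellipse with axes comparable to $1$ and $r$, the long axis lying in $\ker(W-A(t_0))$. Then $(W-A(t))Y$ has diameter $O(r)$ and area $O(r^{m+1})$, so $S\lesssim r\delta$. Now \eqref{test} forces $p-2+p/q\ge m(p-2)$. Finally $\E=B_\delta$ and $J=T$ force $q\le2p'$.

For the last assertion let $H=\frac12\ddot A\dot A^{-1}$ at $t_0$, and take $W=A(t_0)+W'\dot A(t_0)$ with $W'$ nilpotent. Then
$$\det(W-A(t_0+u))=\det\dot A(t_0)\,\big(1+\tr(W'H)\big)u^2+O(u^3).$$
The nilpotent matrices are closed under scalar multiples and span the traceless matrices. So we can arrange that $\tr(W'H)=-1$.
\end{proof}

\begin{prop}\label{order}
Let $C$ be non-scalar with $C^2\neq0$. Let $A=B$ with $T\subset[-1,1]$, or $A=B^{-1}$ with $T\subset[-1,1]\setminus\{0\}$. Then $A$ has order $3$ if $\Delta$ has no zero in $T$, and order $4$ otherwise. Moreover, $B^{-1}$ has order at most $4$ for every $C$.
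\end{prop}
\begin{proof}
Up to a factor comparable to $1$, $\det(W-A)$ is either $\det(W-B)$ or $\det(I-WB)$. Both have the form
$$D(t)=c_0+c_1t+c_2t^2+c_3(t^3\tr C+t^4\det C),$$
with $c_3=1$ in the first case and $c_0=1$ in the second. So the polynomial $D$ has norm $\gtrsim1$, and $D'''=6c_3\Delta$. Since $\sup_J|D|\gtrsim|J|^j|D^{(j)}(t)|$ for $t\in J$, the order is at most $4$, and at most $3$ if $\Delta\ne0$ on $T$. A triple zero of $D$ at a zero of $\Delta$ is quadruple.

It remains to find triple zeros by Proposition~\ref{neg}. In the two cases $\ddot A\dot A^{-1}$ equals
$$2C(I+2tC)^{-1}\qquad\text{and}\qquad-\tfrac2tI-2tC^2(I+tC)^{-1}(I+2tC)^{-1}.$$
The first is never scalar. The second is scalar only if $C^2$ is a multiple of $I+3tC$, which by Cayley--Hamilton means $\tr C+3t\det C=0$. This excludes at most one $t\ne0$, and that $t$ is not a zero of $\Delta$.
\end{proof}

\section{Geometric methods}\label{sec:geom}
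We now show that there are no other obstructions.

\begin{thm}\label{main}
Consider a linear family in $\R^3$.
\begin{enumerate}
\item[(i)] Let $2\le p\le5/2$ and $p\le q\le2p'$. Then \eqref{best} holds if and only if, for every $\eps>0$, the right side of \eqref{test} is $O_\eps(\delta^{p-3-\eps})$ uniformly over intervals $J$ and ellipsoids $\E$.
\item[(ii)] Suppose that $A$ has order at most $m$, where $m\ge3$. Then \eqref{best} holds whenever $p\ge2$ and \eqref{region} is satisfied. Also
\begin{equation}\label{beyond}
\|\K\|_{p\to p}\lesssim_\eps\delta^{-\frac{m+1-p}{mp}-\eps}\qquad\text{for }2+\tfrac1{m-1}\le p\le1+\tfrac m2 .
\end{equation}
\end{enumerate}
\end{thm}

Propositions~\ref{neg} and \ref{order} then give the following.

\begin{cor}\label{cor}
Let $n=3$, and let $C$ be non-scalar with $C^2\ne0$. Put $m=3$ if $\Delta$ has no zero in $T$, and $m=4$ otherwise. For $p\ge2$, each of $\K$ and $\N$ satisfies \eqref{best} precisely in the region \eqref{region}, and satisfies \eqref{beyond} with the best possible exponent. For every $C$ we have $\|\N\|_{3\to3}\lesssim_\eps\delta^{-1/6-\eps}$.
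\end{cor}

The omitted cases are already understood. If $C\ne0=C^2$, then $\K$ satisfies \eqref{best} for no $p>2$ \cite{W}. The others are straight lines in disguise, since $B$ is scalar when $C$ is, and $B^{-1}=t^{-1}I-C$ when $C^2=0$. For lines, \eqref{best} with $p=q=3$ is announced in \cite{O1}.

\subsection{The Hairbrush Lemma}
In this subsection $d\geq2$ is arbitrary and $T=[0,1]$. A family is \emph{regular} on a ball $U$ of radius $\rho$ if, on $T\times3U$,
\begin{equation}\label{reg}
|\partial_t^j\partial_z^\alpha\pi|\lesssim_{j,\alpha}\rho^{1-|\alpha|}\quad(\alpha\neq0),\qquad
|\pi_tz-\pi_tz'|+|\pi_sz-\pi_sz'|\gtrsim|t-s||z-z'|.
\end{equation}
For $t\ne\theta$ and $v\in\R^d$, define $\mathbf n\in\R^{2d}$ by $d\pi_t\mathbf n=0$ and $d\pi_\theta\mathbf n=v$, the derivatives being taken at $z$. Put
\begin{equation}\label{e}
e_z(t;\theta,v):=d\dot\pi_t\mathbf n=-M_z(t)\dot A_z(t)\big(A_z(t)-A_z(\theta)\big)^{-1}M_z(\theta)^{-1}v .
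\end{equation}
If a stem meets the curve $z$ at height $\theta$ with relative velocity $v$, this is the direction in which the bristles fan out at height $t$.

Fix integers $a\ge10$ and $k$. Let $K$ be a sufficiently large integer, let $\kappa=K^{-a}$, and let $\J$ be the partition of $T$ into $K$ equal intervals. Implicit constants may depend on $a$, $k$ and the constants in the hypotheses, but not on $K$, $\delta$ or $\rho$.

Given $0\le f\le1$, tile $\R^d$ by $\delta$-cubes. On each cube let $F(\cdot,t)$ be the average of $f(\cdot,t)$ over the concentric ball whose radius is a large multiple of $\delta$. Convolve $F$ with a suitable positive kernel to get $G\ge F$ with frequencies in $|\xi|\le1/\delta$. Using smooth multipliers write
$$G=\lo+\hi,\qquad\hi=\sum_\sigma G_\sigma .$$
Here $\lo$ has frequencies $|\xi|\le2/(K\delta)$, $\hi$ has frequencies $|\xi|\ge1/(K\delta)$, and $\sigma$ runs over boundedly overlapping sectors of aperture $1/K$. The functions $F,\lo,\hi$ are $O(1)$ and have $L^2$ norm $O(\|f\|_2)$. Also $\sum\|G_\sigma\|_2^2\lesssim\|f\|_2^2$, and summing over dyadic shells gives $\|G_\sigma\|_\infty\lesssim\log K$.

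Split each $G_\sigma$ into \emph{pieces} $h$, using sectors of aperture $\kappa$ and the partition of $T$ into intervals of length $\kappa$. Let $\xi_h$ be a unit vector in the sector of $h$, and $t_h$ a point of its interval. There are $O(\kappa^{-d})$ pieces in all, each with $\|h\|_2\lesssim\|f\|_2$. Call $h$ \emph{active} at $z$ if $|Xh(z)|\ge\kappa^{d+1}\lambda$. Any collection of inactive pieces contributes $O(\kappa\lambda)$ to $XG(z)$.

\begin{lem}[Hairbrush Lemma]\label{brush}
There is $b=b(d)\geq d$ with the following property. Let the family be regular on $U$, with $K^2\le\rho/\delta\lesssim K^k$. Let $\nu$ be a measure on $U$ with $X_\delta f\ge\lambda>0$ on $\supp\nu$. Then either
\begin{equation}\label{broad}
\lambda^2\|\nu\|\lesssim\kappa^{-b}\delta^{-d}\big(\nu^*(B_\delta)\,\|\nu\|\,\delta/\rho\big)^{1/2}\|f\|_2^2,
\end{equation}
or there is a measure $\nu'\le\nu*\1_{B_\delta}/|B_\delta|$ with $\|\nu'\|\ge\|\nu\|/3$, carried by points $z$ of the following kinds.
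\begin{enumerate}
\item[(i)] $z\in U_j$ and $X_\delta f_j(z)\gtrsim\lambda$ for some $j$. Here the $U_j$ are balls of radius $\rho/K$, $0\le f_j\le1$, and $\sum\|f_j\|_2^2\lesssim\|f\|_2^2$.
\item[(ii)] $X_\delta(F\1_J)(z)\gtrsim\lambda$ for some $J\in\J$.
\item[(iii)] $XG(z)\gtrsim\lambda$, and there are $K^{-1}$-separated heights $\theta_1,\dots,\theta_d$ and unit vectors $v_1,\dots,v_d$ such that every active piece with $\min_i|t_h-\theta_i|\ge1/K$ satisfies
\begin{equation}\label{degen}
|\xi_h\cdot e_z(t_h;\theta_i,v_i)|\le\kappa^{1/4}\qquad(1\le i\le d).
\end{equation}
\end{enumerate}
\end{lem}

We postpone the proof to Section~\ref{sec:brush}. Note that $(\nu')^*\le\nu^*$. To exploit (iii) we use the polynomial
\begin{equation}\label{Q}
Q(A):=\det\big(\adj(A-A_1)v_1',\dots,\adj(A-A_d)v_d'\big),\qquad A_i=A_z(\theta_i),\quad v_i'=M_z(\theta_i)^{-1}v_i.
\end{equation}
The $d$ vectors $e_z$ in \eqref{degen} have length $O(K)$, so their determinant is $O(K^{d-1}\kappa^{1/4})$. By \eqref{e}, therefore, \eqref{degen} implies
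\begin{equation}\label{Qsmall}
|Q(A_z(t_h))|\lesssim K^{d-1}\kappa^{1/4}.
\end{equation}

\subsection{A weighted estimate}
Return to linear families in $\R^3$, and fix $p\ge2$. Say that $\Omega$ \emph{controls} $\nu$ at scale $\delta$ if
\begin{equation}\label{control}
|J|^{p-1}\big(\nu^*(\E)\,\nu^*(\Lambda\E)/\Lambda\big)^{1/2}\le\Omega\,S(J,\E)
\end{equation}
for all intervals $J$, all $\Lambda\ge1$ and all ellipsoids $\E\supset B_\delta$ centred at $0$.

\begin{prop}\label{weighted}
Let $\nu$ be supported in a fixed ball and controlled by $\Omega$ at scale $\delta$. If $0\le f\le1$ and $X_\delta f\ge\lambda$ on $\supp\nu$, then $\lambda^p\|\nu\|\lesssim_\eps\delta^{-\eps}\Omega\|f\|_2^2$.
\end{prop}

For such $\nu$ it is enough, up to constants, to check \eqref{control} for $\E\subset B_{O(1)}$. To see this, replace $\E$ by an ellipsoid comparable to its intersection with a large ball.

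We need a class of families that survives rescaling. Call $A$ \emph{normalised of degree $N$} on $[0,1]$ if
\begin{enumerate}
\item[(a)] $A(t)=tI+O(t^3)$ as $t\to0$;
\item[(b)] for some $g\sim1$, the functions $g$, $gA$ and $g\det A$ are polynomials of degree at most $N$;
\item[(c)] $|A|\lesssim1$ and $|\det(A(t)-A(s))|\gtrsim|t-s|^2$.
\end{enumerate}
By (b), any linear combination of $1$, $\det A$ and the entries of $A$ has its derivatives bounded by a multiple of its supremum. So a normalised family is regular on every ball.

\begin{lem}\label{rescale}
Let $A$ satisfy (b) on $J=[t_0,t_0+r]$, with bounded derivatives and $|\det\dot A|\gtrsim1$. If $r$ is small, then $\pi_{t_0+ru}=R_u\tilde\pi_uL$ for $0\le u\le1$. Here $\tilde\pi$ is normalised of degree $N$, $R_u=I+O(r)$, and $L$ is invertible with $|L|\lesssim1$.
\end{lem}
\begin{proof}
Let $A'(u)=r^{-1}(A(t_0+ru)-A(t_0))\dot A(t_0)^{-1}$, and let $H=O(r)$ be its coefficient of $u^2$. Put
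$$R_u=I+A'(u)H,\qquad\tilde A=R^{-1}A',\qquad Lz=\big(\pi_{t_0}z,\ r\dot A(t_0)y+H\pi_{t_0}z\big).$$
The identity and (a) follow by substitution. Condition (c) holds because $\tilde A=uI+O(r)$ in $C^1$. For (b) take $\tilde g=g\det R$. Indeed $\det R$, $\det R\cdot\tilde A=A'+\det A'\adj H$ and $\det R\det\tilde A=\det A'$ are all linear combinations of $1$, $\det A$ and the entries of $A$.
\end{proof}

In this situation put $\tilde f(x,u)=f(R_ux,t_0+ru)$ and $\tilde\nu=L_*\nu$, and let $\tilde\delta$ be a large multiple of $\delta$. Then $\tilde\nu$ is controlled at scale $\tilde\delta$ by some $\tilde\Omega$, and
\begin{equation}\label{time}
\tilde X_{\tilde\delta}\tilde f(Lz)\gtrsim r^{-1}X_\delta(f\1_J)(z),\qquad\|\tilde f\|_2^2\sim r^{-1}\|f\1_J\|_2^2,\qquad\tilde\Omega\sim r^{1-p}\Omega .
\end{equation}
The powers of $r$ cancel in the inequality $\lambda^p\|\nu\|\lesssim\Omega\|f\|_2^2$.

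\begin{proof}[Proof of Proposition~\ref{weighted}]
First let $A$ be normalised of degree $N$, and take $a=4N+12$. Allow $\nu$ to be supported in any ball of radius $\rho\ge\delta$. We prove by induction on $k$, for all such families at once, that
\begin{equation}\label{claim}
\Theta:=\frac\rho\delta\cdot\frac{\|\nu\|}{\Omega\delta^2}\lesssim K^k\quad\Longrightarrow\quad\lambda^p\|\nu\|\lesssim(\log K)^{O_k(1)}\kappa^{-b}\,\Omega\|f\|_2^2 .
\end{equation}
By Cauchy--Schwarz, $\lambda^p\le\lambda^2\lesssim\delta^{-2}\|f\|_2^2$. So \eqref{claim} is trivial if $\|\nu\|\lesssim K^4\Omega\delta^2$, and in particular if $k=0$. Since \eqref{control} gives $\|\nu\|\lesssim\Omega\rho^2$, we may assume that $K^2\le\rho/\delta\lesssim K^k$ and apply the Hairbrush Lemma. If \eqref{broad} holds we are done, by \eqref{control} with $\E=B_\delta$ and $\Lambda=\rho/\delta$. Otherwise we must bound $\|\nu'\|$.

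\emph{Points of the third kind.} Fix such a $z$, and put $w_i=v_i^\perp$. For $2\times2$ matrices \eqref{Q} becomes
$$Q(A(t))=\det\big((A(t)-A_1)^{\mathrm t}w_1,\ (A(t)-A_2)^{\mathrm t}w_2\big),$$
so $gQ(A)$ is a polynomial in $t$ of degree at most $N$.

If $\sup_t|Q(A(t))|\ge K^{-2}$, then \eqref{Qsmall} and our choice of $a$ place $t_h$ within $O(1/K)$ of one of the complex roots of this polynomial. Hence all active pieces lie over $O(1)$ intervals of $\J$.

Suppose instead that $\sup_t|Q(A(t))|<K^{-2}$. By (a) the coefficient of $t^2$ is $\det(w_1,w_2)$, so $w_2=\pm w_1+O(K^{-2})$. Therefore
$$\det\big((A(t)-A_1)^{\mathrm t}w_1,\beta\big)=O(K^{-2}),\qquad\text{where }\beta=(A_1-A_2)^{\mathrm t}w_1,\quad|\beta|\gtrsim1/K.$$
Subtracting the value at $t=0$ gives $\det(A(t)^{\mathrm t}w_1,\beta/|\beta|)=O(1/K)$. Differentiating at $0$ shows that $\beta/|\beta|=\pm w_1+O(1/K)$. Thus
\begin{equation}\label{flat}
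w_1\cdot A(t)v_1=O(1/K)\qquad\text{for all }t,
\end{equation}
and the same holds for $\dot A$. The matrices $\dot A(t)$ and $(A(t)-A_1)/(t-\theta_1)$ are bounded with bounded inverses, and they preserve the line of $v_1$ up to an angle $O(1/K)$. So $e_z(t;\theta_1,v_1)$, which has length $\gtrsim1$, lies within this angle of that line. Now \eqref{degen} gives $\xi_h=\pm w_1+O(1/K)$.

Call a sector $\sigma$ \emph{flat} if \eqref{flat} holds with $w_1$ its central direction and $v_1$ perpendicular to it. In both cases we have found a union $Z$ of $O(1)$ intervals of $\J$, and $O(1)$ flat sectors, such that every active piece lies over $Z$ or belongs to one of these sectors. Consequently
$$\lambda\lesssim X|\lo|(z)+\max_{J\in\J}X(|\hi|\1_J)(z)+\max_{\sigma\text{ flat}}X|G_\sigma|(z).$$

\emph{The induction.} Split $\nu'$ into parts according to which ball, interval or sector is responsible, or whether $\lo$ is. Each part is still controlled by $\Omega$. We apply the inductive hypothesis to each, using \eqref{sharp} and normalising the functions to be at most $1$.

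For a ball $U_j$ the radius falls by a factor $K$. For $\lo$ the scale becomes $K\delta$. For an interval $J$ we use Lemma~\ref{rescale} and \eqref{time} with $r=1/K$, and the function $F\1_J$ or $(\hi)^\sharp\1_J$.

For a flat sector, rotate so that its central direction is the first axis. Then $A_{12}=O(1/K)$. Put $D=\operatorname{diag}(1,1/K)$ and apply $D$ to $x$, $\omega$ and $y$. The new matrix $DAD^{-1}$ is again normalised, and the radius does not increase. The image of $G_\sigma$ has frequencies $O(1/\delta)$ and squared norm $K^{-1}\|G_\sigma\|_2^2$. The image of the measure is controlled at scale $\delta$ by $K\Omega$, because the areas $|\pi_t\E|$ are divided by $K$. These two factors cancel.

In all four cases $\Theta$ falls to $O(K^{k-1})$. So each part obeys \eqref{claim}, with $f$ replaced by $f_j$, $\lo$, $F\1_J$, $\hi\1_J$ or $G_\sigma$. The squared norms of these functions add up to $O(\|f\|_2^2)$, which proves \eqref{claim}.

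\emph{Smooth families.} Cut $T$ into intervals of length about $r=\delta^{1/N}$. For each $z\in\supp\nu$, one of them has $X_\delta(f\1_J)(z)\gtrsim r\lambda$. On $J$ replace $A$ by its Taylor polynomial of degree $N$. This moves the curves by $O(\delta)$, and changes $|\pi_t\E|$ by a bounded factor when $B_\delta\subset\E\subset B_{O(1)}$. Lemma~\ref{rescale} now gives a normalised family of degree $2N$, with $\Theta\lesssim\delta^{-3}$. Apply \eqref{claim} with $K\sim\delta^{-3/k}$ and sum over $J$. Apart from logarithms the loss is $\delta^{-p/N-3ab/k}$. Choose $N$ large, and then $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
We may confine $\omega$ to a ball. It suffices to prove restricted weak type bounds, since interpolation with the trivial bounds costs only $\delta^{-\eps}$. Choose a maximal $\delta$-separated set of directions at which $\K\1_E>\lambda$. Let $\nu$ give mass $\delta^2$ to one witnessing curve in each of them, and put $\mu=\|\nu\|\gtrsim|\{\K\1_E>\lambda\}|$.

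Let $P\E$ have semi-axes $w\le l\lesssim1$. Then $\nu^*(\Lambda\E)\lesssim\min(\mu,\Lambda w,\Lambda^2wl)$. So $(\nu^*(\E)\nu^*(\Lambda\E)/\Lambda)^{1/2}$ is bounded by a multiple of each of
$$wl^{1/2},\qquad\mu^{1/4}(wl)^{3/4},\qquad\mu^{3/4}(wl)^{1/4}.$$

(i) Necessity is \eqref{test}. For sufficiency put $\gamma=1-p/q$, so that $0\le\gamma\le\frac{3-p}2$. Geometric means of the three bounds give
$$\big(\nu^*(\E)\nu^*(\Lambda\E)/\Lambda\big)^{1/2}\lesssim\mu^\gamma w^{1-\gamma}l^{\min(1/2+\gamma,\,1-\gamma)}\lesssim\mu^\gamma w^{1-\gamma}l^{p-2+\gamma}.$$
The hypothesis, applied to $\E/l$ at scale $\delta/l$, gives
$$|J|^{p-1}w^{1-\gamma}l^{p-2+\gamma}\lesssim\delta^{p-3-\eps}S(J,\E).$$
So $\nu$ is controlled by $O(\mu^\gamma\delta^{p-3-\eps})$. Proposition~\ref{weighted} yields $\lambda^p\mu^{p/q}\lesssim\delta^{p-3-2\eps}|E|$, as required. Observe that the hypothesis was needed only for ellipsoids with $l=1$.

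(ii) Let $l=1$, $r=|J|$ and $S=S(J,\E)$. We claim that
\begin{equation}\label{three}
S\gtrsim wr^m,\qquad S\gtrsim\delta r,\qquad S\gtrsim w\min(r^2,\delta).
\end{equation}
Choose $u_1,u_2\in\E$ projecting to the long and short semi-axes of $P\E$. Then $D(t):=\det(\pi_tu_1,\pi_tu_2)$ is $O(S)$ on $J$, and equals $\pm w\det(W-A(t))$ for some $W$. This gives the first bound. Since $\pi_t\E$ contains a $\delta$-disc, $|\pi_tu_i|\lesssim S/\delta$ on $J$. As $\dot A$ is invertible, the second bound follows. Taylor expansion at the midpoint $t_0$ of $J$ gives
$$D(t_0+s)+D(t_0-s)-2D(t_0)=\pm2s^2w\det\dot A(t_0)+O(s^2S/\delta+s^3w).$$
Taking $s$ to be a small multiple of $r$ gives the third bound.

It follows that
$$S\gtrsim w\,\delta r\,(r/\delta)^\beta\qquad\text{for }0\le\beta\le\tfrac1{m-1}.$$
For $r\le\delta$ this comes from the second bound, and for $r^2\le\delta\le r$ from the third. For $\delta\le r^2$ it comes from $S\gtrsim w(r^m)^{\frac1{m-1}}\delta^{\frac{m-2}{m-1}}$.

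Now assume \eqref{region}. By H\"older's inequality we may suppose that $q\ge p$. Take $\beta=q(p-2)/p$ and form a geometric mean with $S\gtrsim\delta r$. We get $S\gtrsim w^{p/q}r^{p-1}\delta^{3-p}$, which is the hypothesis of (i).

Finally, \eqref{three} gives $S\gtrsim wr^{m/2}\delta^{1/2}$. Use its first and third bounds if $\delta\le r^2$, and its second and third otherwise. After dilation this reads $S\gtrsim wl^{1/2}r^{m/2}\delta^{1/2}$ for general $l$. So for $p=1+\frac m2$ the measure $\nu$ is controlled by $O(\delta^{-1/2})$. Proposition~\ref{weighted} gives the upper endpoint of \eqref{beyond}. The lower endpoint is \eqref{best}, and interpolation completes the proof.\qed

\section{Results for most curves}\label{sec:most}
We now allow any phase, in any dimension $n\ge3$. We work near a base curve $z=0$ and the height $t=0$. Let $\mathcal P$ be the space of polynomials of degree at most $d(d-1)$ on the symmetric $d\times d$ matrices. When $d=2$, let it be just the span of $1$, the entries and the determinant. In either case $\mathcal P$ contains the polynomials \eqref{Q}.

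\begin{defn}
The phase has \emph{finite type} if there is no non-zero $Q\in\mathcal P$ for which $Q(A_0(t))$ vanishes to infinite order at $t=0$.
\end{defn}

For $n=3$ this is the finite contact order condition of \cite{DGGZ}.

\begin{thm}\label{generic}
The phases of finite type form an open dense set in the $C^\infty$ topology. For each of them, with the variables confined to sufficiently small neighbourhoods, every curved Kakeya set has Hausdorff dimension at least $\frac{n+2}2$.
\end{thm}

\begin{lem}\label{nonzero}
On sufficiently small neighbourhoods, the polynomial \eqref{Q} has norm $\gtrsim K^{-d(d-1)}$ in $\mathcal P$ whenever the $\theta_i$ are $K^{-1}$-separated and the $v_i$ are unit vectors.
\end{lem}
\begin{proof}
We have $A_i-A_j=(\theta_i-\theta_j)H_{ij}$, where $H_{ij}$ is symmetric and as close as we wish to the invertible matrix $H=\dot A_0(0)$.

There is an $H$-orthogonal basis $(u_i^0)$ with $u_i^0\cdot v_i'\ne0$ for all $i$. Indeed, take any $H$-orthogonal basis and move it by a generic element of the connected isometry group of $H$, noting that the orbit of a non-null vector spans $\R^d$. By compactness we may choose the basis from a finite list, with $|u_i^0\cdot v_i'|\gtrsim1$.

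Successively add to $u_j^0$ a small combination of $u_1^0,\dots,u_{j-1}^0$, so that the resulting vectors satisfy $u_j\cdot H_{ij}u_i=0$ for $i<j$. This is possible because each linear system is close to an invertible diagonal one.

Define a bounded matrix $A$ by $Au_i=A_iu_i$. It is symmetric, since $u_j\cdot(A_i-A_j)u_i=0$. Moreover $(A-A_i)u_j=(\theta_j-\theta_i)H_{ij}u_j$ for $j\neq i$, and these vectors have uniformly independent directions. Hence $\adj(A-A_i)=c_iu_iu_i^{\mathrm t}$ with $|c_i|\gtrsim K^{-(d-1)}$. It follows that $|Q(A)|\gtrsim K^{-d(d-1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}]
Since $\mathcal P$ is finite-dimensional, finite type means that for some $l$ the map sending $Q$ to the $l$-jet of $Q(A_0(t))$ is injective. This is an open condition. Its failure is an algebraic condition on the $l$-jet of $A_0$. That condition is non-trivial for large $l$, as we see by taking the independent entries of $A_0$ to be $t,t^D,t^{D^2},\dots$ with $D>d(d-1)$. Adding $\frac12y^{\mathrm t}H(t)y$ to the phase adds $H(t)$ to $A_0(t)$, so density follows.

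Now fix a phase of finite type. On small neighbourhoods $\sum_{j\le l}|\partial_t^jQ(A_z(t))|\gtrsim\|Q\|$, so the van der Corput sublevel lemma gives
\begin{equation}\label{sub}
|\{t:|Q(A_z(t))|\le\eta\|Q\|\}|\lesssim\eta^{1/l}.
\end{equation}
The family is regular there, because $z\mapsto(\pi_tz,(\pi_sz-\pi_tz)/(s-t))$ is $C^1$-close to a fixed invertible affine map. Rescale the $t$-interval to $[0,1]$ and take $a=4(l+d^2)$.

Let $\nu$ be supported in a ball of radius $\rho$, where $1\le\rho/\delta\lesssim K^k$, and suppose that $\nu^*(B_r)\lesssim r^d$ for $r\ge\delta$. Let $0\le f\le1$, with $X_\delta f\ge\lambda\gtrsim K^{-1/2}$ on $\supp\nu$. We prove by induction on $k$ that
\begin{equation}\label{claim2}
\lambda^2\|\nu\|\lesssim\kappa^{-b}(\rho/\delta)^{(d-1)/2}\|f\|_2^2 .
\end{equation}
If $\rho/\delta\lesssim K^2$, this follows from $\lambda^2\lesssim\delta^{-d}\|f\|_2^2$. Otherwise apply the Hairbrush Lemma. The bound \eqref{broad} implies \eqref{claim2}. Points of the first kind are handled by induction in each $U_j$. There are none of the second kind, since $X_\delta(F\1_J)\le1/K$.

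At a point of the third kind, \eqref{Qsmall}, Lemma~\ref{nonzero} and \eqref{sub} show that the intervals of the active pieces have total length $O(1/K)$. Hence $|X\hi(z)|\lesssim1/K$, and so $X|\lo|(z)\gtrsim\lambda$. By \eqref{sharp} we can use induction at scale $K\delta$. Each step spreads the support by only a small fraction of $\rho$, so we remain in the region of regularity. This proves \eqref{claim2}.

Take $K\sim\delta^{-1/k}$, and let $\nu$ give mass $\delta^d$ to curves in $\delta$-separated directions. For $k$ large and $\lambda\ge\delta^{1/(2k)}$ we obtain
$$\lambda^2|\{\K\1_E>\lambda\}|\lesssim\delta^{-\frac{n-2}2-\eps}|E|.$$
For smaller $\lambda$ we have the trivial bound $\delta^{-d}|E|$. So with $p=2+2kd$, the operator $\K$ has restricted weak type $(p,p)$ with constant $O(\delta^{-\alpha})$, where $p\alpha=\frac{n-2}2+\eps$. By \cite[Proposition 3]{W}, such a bound implies that Kakeya sets have Hausdorff dimension at least $n-p\alpha$.
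\end{proof}

\section{Proof of the Hairbrush Lemma}\label{sec:brush}
We begin with the $L^2$ estimate that takes the place of Wolff's planes. Given a piece $h$ and a stem $z_0\in2U$, let $\Sigma_h(z_0)$ be the set of $(z,\theta)\in2U\times[1/K,1-1/K]$ such that
$$|\pi_\theta z-\pi_\theta z_0|\le\sqrt d\,\delta,\qquad|\theta-t_h|\ge1/K,\qquad|\xi_h\cdot e_z(t_h;\theta,\dot\pi_\theta z_0-\dot\pi_\theta z)|\ge\kappa^{1/2}\rho .$$
In this section, exponents written $O(1)$ depend only on $d$.

\begin{lem}\label{L2}
We have $\displaystyle\int_{\Sigma_h(z_0)}|Xh(z)|^2\,dz\,d\theta\lesssim\kappa^{-O(1)}\delta^{d+1}\rho^{-1}\|h\|_2^2$.
\end{lem}
\begin{proof}
Subtract from $x$ the curve at the centre of $U$, and dilate $x$ and $z$ so that $\rho=1$. Cover $\Sigma_h(z_0)$ by $\kappa^{-O(1)}$ balls of radius $\kappa$, and let $\chi(z,\theta)$ be a bump function adapted to one of them. Let $\Phi=\phi((\pi_\theta z-\pi_\theta z_0)/\delta)$, where $\phi\geq0$ is a bump function equal to $1$ on $B_{\sqrt d}$. Write $h_t=h(\cdot,t)$. Then
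$$\int\chi\Phi|Xh|^2\,dz\,d\theta=\iint\Psi(s,t)\,ds\,dt,\qquad\Psi(s,t):=\int\chi\Phi\,h_s(\pi_sz)\overline{h_t(\pi_tz)}\,dz\,d\theta .$$
By \eqref{reg}, the map $z\mapsto(\pi_tz,\pi_\theta z)$ is injective with Jacobian $\gtrsim K^{-2d}$. So Cauchy--Schwarz gives $|\Psi|\lesssim K^{2d}\delta^d\|h_s\|_2\|h_t\|_2$. This disposes of the range $|s-t|\le\kappa^{-3}\delta$.

For the remaining range consider the vector field
$$V=\partial_\theta+\mathbf n\cdot\nabla_z,\qquad\text{where }d\pi_t\mathbf n=0,\quad d\pi_\theta\mathbf n=\dot\pi_\theta z_0-\dot\pi_\theta z .$$
It annihilates both $\Phi$ and $h_t(\pi_tz)$. The derivatives of $\mathbf n$ of order $j\geq0$ are $O(K^{j+1})$. Write $h_s$ as a Fourier integral. The phase $\xi\cdot\pi_sz$ satisfies
$$V(\xi\cdot\pi_sz)=(s-t)|\xi|\,u,\qquad u:=\frac\xi{|\xi|}\cdot\frac{d\pi_s-d\pi_t}{s-t}\,\mathbf n .$$
On $\supp\chi$, the function $u$ differs by $O(K^2\kappa)$ from the value of $\xi_h\cdot e_z$ at a point of $\Sigma_h(z_0)$. So $|u|\ge\frac12\kappa^{1/2}$, and the derivatives of $1/u$ of order $j$ are $O(\kappa^{-1/2-j})$. Since $|\xi|\ge1/(K\delta)$, each integration by parts along $V$ gains a factor
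$$O\big(K\kappa^{-3/2}/(|s-t||\xi|)\big)=O(K^2\kappa^{3/2})=O(\kappa).$$
Also $\|\hat h_s\|_1\lesssim\delta^{-d/2}\|h_s\|_2$ and $\|h_t\|_\infty\lesssim\delta^{-d/2}\|h_t\|_2$. As $\delta\gtrsim K^{-k}$, integrating by parts $k(2d+1)$ times gives $|\Psi|\lesssim\delta^{d+1}\|h_s\|_2\|h_t\|_2$, which is enough.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{brush}]
Let $\nu_1=\nu*\1_{B_\delta}/|B_\delta|$. Its density is $O(\nu^*(B_\delta)\delta^{-2d})$, and on its support $XG\ge XF\ge\lambda_1$ for some $\lambda_1\sim\lambda$. Cover the support by boundedly overlapping balls $U_j$ of radius $\rho/K$.

For each cube $R$ of the tiling put $\mu(R,\theta)=\nu_1\{z:\pi_\theta z\in R\}$. Call $(R,\theta)$ \emph{light} if
$$\mu(R,\theta)\le\mu_0F(R,\theta),\qquad\text{where }\mu_0:=c\lambda\|\nu\|\delta^d\|f\|_2^{-2}$$
and $c$ is a small constant. Then
$$\int X(F\1_{\rm light})\,d\nu_1\le\mu_0\delta^{-d}\|F\|_2^2\le\lambda_1\|\nu\|/100.$$
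So after discarding a tenth of the mass we have $X(F\1_{\rm light})\le\lambda_1/10$.

Let $E_j$ consist of those $(R,\theta)$ for which more than half of $\mu(R,\theta)$ comes from $2U_j$. Each pair lies in $O(1)$ of these sets, because the corresponding balls $2U_j$ must meet. Put $f_j=F\1_{E_j}$. A point $z\in U_j$ with $Xf_j(z)\ge\lambda_1/10$ is of the first kind. A point with $X(F\1_J)(z)\ge\lambda_1/(30d)$ for some $J\in\J$ is of the second kind. Here we use that $X_\delta\gtrsim X$ on non-negative functions that are constant on the cubes.

Call a height $\theta$ \emph{good} for $z$ if for every unit vector $v$ there is an active piece with
$$|t_h-\theta|\ge1/K\qquad\text{and}\qquad|\xi_h\cdot e_z(t_h;\theta,v)|>\kappa^{1/4}.$$
If $d$ heights that are not good are $K^{-1}$-separated, then $z$ is of the third kind. Otherwise all heights outside at most $3d$ intervals of $\J$ are good and lie in $[1/K,1-1/K]$.

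If the points of the three kinds carry a third of the mass, we are done. If not, the remaining undiscarded points form a set $Y$ with $\nu_1(Y)\ge\|\nu\|/2$. Take $z\in Y\cap U_j$. Remove the $3d$ intervals, and also the heights at which the curve is in a light cube or in $E_j$. The integral of $F(\pi_\theta z,\theta)$ over the remaining heights is at least $\lambda_1/2$.

At each of these heights, the stems $z_0\notin2U_j$ that pass through the same cube have mass at least $\frac12\mu_0F(\pi_\theta z,\theta)$. Such a stem has $|z-z_0|\ge\rho/K\ge K\delta$. Apply \eqref{reg} and Taylor's theorem at $\theta$ and at a height a small constant away. This gives $|\dot\pi_\theta z_0-\dot\pi_\theta z|\gtrsim\rho/K$. Since $\theta$ is good, $(z,\theta)\in\Sigma_h(z_0)$ for some active $h$.

Integrating over $z$, $\theta$ and $z_0$, and then using Lemma~\ref{L2}, we find
\begin{align*}
\|\nu\|\cdot\mu_0\lambda\cdot(\kappa^{d+1}\lambda)^2&\lesssim\sum_h\int\!\!\int_{\Sigma_h(z_0)}|Xh(z)|^2\,d\nu_1(z)\,d\theta\,d\nu_1(z_0)\\
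&\lesssim\kappa^{-O(1)}\|\nu\|\,\nu^*(B_\delta)\,\delta^{1-d}\rho^{-1}\|f\|_2^2 .
\end{align*}
Substituting the value of $\mu_0$ and taking square roots gives \eqref{broad}.
\end{proof}

\section{Final remarks}
Corollary~\ref{cor} settles Question~\ref{que} for parabolas in $\R^3$. It determines $\|\K\|_{p\to p}$ itself, up to factors $\delta^{-\eps}$, only for $p\le1+\frac m2$. One expects \eqref{beyond} to persist up to $p=m+1$, which would imply that the sets have full dimension.

For the Kakeya operator in two cases, this follows from our work together with the Kakeya maximal conjecture for lines, a consequence of the result announced in \cite{O2}. If $m=4$, the lifting in \cite[Section 2]{N2} bounds $\|\K\|_{5\to5}$ by the corresponding norm for lines in $\R^5$. If $C^2\ne0=\det C$, it bounds $\|\K\|_{4\to4}$ by the norm for lines in $\R^4$. Interpolation with \eqref{beyond} then gives the sharp exponent for all larger $p$. When $m=3$ and $\det C\ne0$ the lifting reaches only $p=5$, and we cannot prove the expected $L^4$ bound.

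We have not found the sharp exponents for non-linear families or for $n\ge4$. Nor do we expect Theorem~\ref{generic} to be sharp, since generic phases may well force dimension $n$ \cite{N2}.

\end{document}
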